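\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=26mm,a4paper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\renewcommand\d{\partial}
\newcommand\R{\mathbf R}
\newcommand\eD{\mathrm e}
\newcommand\dD{\,\mathrm d}
\newcommand\One{\mathbf 1}
\newcommand\cZ{\mathcal Z}
\newcommand\cH{\mathcal H}
\newcommand\eps{\varepsilon}

\title{Resolution into traveling waves for nonconvex scalar balance laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the large-time behavior of large and rough solutions to one-dimensional scalar balance laws, with no convexity assumption. For a generic flux and a generic source, we prove that the entropy solution arising from a bounded measurable datum, equal to an equilibrium near each infinity, converges in $L^1(\R)$ to a superposition of finitely many traveling waves that move apart, provided that its endstates are not crossed by a periodic relaxation wave. This condition holds for all data lying between their endstates, or on one side of a common endstate, whatever the number of intermediate equilibria and whether the endstates are stable or not. The possible speeds are read on the graph of the flux. An example shows that resolution may fail for degenerate equations.

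\vspace{0.5em}
\noindent{\bf Keywords:} scalar balance laws; nonconvex flux; traveling waves; terraces; zero number.

\vspace{0.5em}
\noindent{\bf AMS Subject Classifications:} 35B40, 35C07, 35L60, 35L65, 35L67, 35B05.
\end{abstract}

\tableofcontents

\section{Introduction}

The stability theory of Duch\^ene, Gar\'enaux and Rodrigues \cite{DR1,DR2,GR} describes the dynamics of a scalar balance law near one of its traveling waves. It is motivated in part by the expectation, formulated in \cite{GR}, that such waves are the elementary pieces of the large-time behavior of solutions that start far from any of them. This paper proves a theorem of that kind for nonconvex fluxes.

\subsection{Overview of the results}

We consider entropy solutions, in the sense of Kru\v zkov \cite{Kr}, to
\begin{equation}\label{eq}
\d_tu+\d_x(f(u))=g(u)\,,\qquad t>0\,,\ x\in\R\,,
\end{equation}
with $f$ and $g$ smooth. A zero $z$ of $g$ is \emph{stable} if $g'(z)<0$ and \emph{unstable} if $g'(z)>0$. Our data are bounded, measurable, and equal to zeros $u_\pm$ of $g$ near $\pm\infty$.

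When $f$ is strictly convex, the asymptotic behavior of such solutions was obtained by Sinestrari and Mascia \cite{Si96,MS}, and that of periodic solutions by Fan and Hale \cite{FH} and Lyberopoulos \cite{Ly94}. These works follow backward characteristics \cite{Da} down to the initial line. Without convexity, contact discontinuities emit characteristics and this method breaks down. New objects also appear, such as fronts led by a contact discontinuity and periodic waves of van der Pol type. To our knowledge, the global results available in that case require a linear source \cite{Ly92}, Riemann data \cite{Si97,Ma00} or monotone data \cite{Ma98}; see the survey opening \cite{DR2}. The results of \cite{DR1,DR2,GR} need no convexity but concern small piecewise smooth perturbations of a single non-degenerate wave. Degenerate waves and compound patterns are listed in \cite{GR} as the main open questions in the scalar case.

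Our main result, Theorem~\ref{th:main}, is that for generic $(f,g)$
\[
u(t,x)=u_-+\sum_{k=1}^p\big(U_k(x-\xi_k(t))-U_k(-\infty)\big)+o(1)\qquad\text{in }L^1(\R)\,,\text{ as }t\to\infty\,,
\]
where $U_k$ is the profile of a traveling wave of speed $\sigma_k$, $\xi_k(t)\sim\sigma_kt$, and the distances between the $\xi_k$ diverge. No smallness, regularity or monotonicity is required of the datum, and no stability is required of the waves. We do need one condition on the endstates, Assumption~\ref{as:data}. It is automatically satisfied in the two classical settings of front propagation, namely data lying between $u_-$ and $u_+$ and data lying on one side of $u_-=u_+$. It also holds for all data when $f''$ does not vanish, and for all data with stable endstates when $g$ is bistable.

The theorem identifies the waves that are selected. Their speeds belong to a finite set: they are slopes of lines that meet the graph of $f$ above two zeros of $g$, or that are tangent to it in one of three specific ways. A selected wave is exactly constant near an unstable endstate. Thus the smooth monostable fronts, whose convective stability is proved in \cite{GR}, never arise from our data. The role played by critical fronts in reaction-diffusion equations is taken here by waves with a jump or a corner at their edge.

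Some hypothesis is necessary. For $f(u)=u^3$ and $g(u)=u-u^3$, Theorem~\ref{th:example} provides small compactly supported data for which resolution fails.

\subsection{Some technical insights}

We do not use characteristics. Our main tool is the fact that the number of sign changes of the difference of two solutions cannot increase. For parabolic equations this is Sturm's principle \cite{Mat,An}. The idea of applying it against a family of traveling waves to obtain propagating terraces comes from that setting \cite{DGM,Po}, and the principle was used for convex balance laws in \cite{FH95}. The parabolic arguments rely on finiteness of the zero number and on unique continuation, and both fail for \eqref{eq}.

The replacement is the following observation (Lemma~\ref{l:flux}). Fix a line of speed $\sigma$ and a level $H$. We build finitely many traveling waves that have a shock with flux $H$ on this line, and whose characteristics all run toward the line. We add up their numbers of intersections with $u$, separately for upward and downward shocks. This gives two Lyapunov functionals \emph{whose difference is the sign of $f(u)-\sigma u-H$ on the line}. Hence the flux through almost every line crosses almost every level finitely many times, and $u$ becomes steady in every moving frame. A uniform version of this bound gives resolution along a set of times of density one.

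Passing to all times is the longest step, since the waves may be unstable and may drift sublinearly. We use lines whose speed differs slightly from that of the waves. Far from the waves the functionals take explicit values, and this forbids any return to a configuration that has been left.

The local lemmas of Section~\ref{s:local} rest on one-dimensional interaction functionals, in the spirit of \cite{GP}. When $g=0$, results close to Lemmas~\ref{l:unif}--\ref{l:finite} are known \cite{BM,Mar,Sil}. We give short proofs that allow a source.

\subsection{Perspectives and outline}

We have not been able to remove Assumption~\ref{as:data} for generic equations. When it fails our functionals may be infinite, and the same obstacle arises for periodic data. We also give no rate of convergence. Already for convex fluxes and periodic data, convergence to unstable waves may be arbitrarily slow; see the discussion in \cite{DR2}.

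Section~\ref{s:results} contains the statements. Sections~\ref{s:local} and~\ref{s:plateaus} describe the local and the large-scale structure of solutions. Section~\ref{s:lines} proves resolution at most times and Section~\ref{s:all} at all times. Section~\ref{s:example} is devoted to the degenerate example.

\section{Framework and statements}\label{s:results}

\subsection{Generic equations}

We set $h_\sigma(v):=f(v)-\sigma v$. If a function $W$ with one-sided limits everywhere is the profile of a traveling wave of speed $\sigma$, then its \emph{flux} $h_\sigma(W)$ is Lipschitz with derivative $g(W)$, and each jump from $W_-$ to $W_+$ satisfies Oleinik's condition
\begin{equation}\label{oleinik}
(W_+-W_-)\,(h_\sigma(v)-h_\sigma(W_\pm))\geq0\qquad\text{for $v$ between $W_-$ and $W_+$}\,.
\end{equation}
In particular $h_\sigma'(W_-)\geq0\geq h_\sigma'(W_+)$. The converse holds for piecewise smooth profiles.

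\begin{definition}
A \emph{coincidence} of slope $\sigma$ is one of the following:
\begin{itemize}
\item[(C0)] a degenerate critical point of $h_\sigma$;
\item[(C1)] a zero $z$ of $g$ that is a critical point of $h_\sigma$;
\item[(C2)] a zero $z$ of $g$ and a critical point $v\neq z$ of $h_\sigma$ such that $h_\sigma(v)=h_\sigma(z)$;
\item[(C3)] two critical points of $h_\sigma$ with the same critical value;
\item[(C4)] two zeros of $g$ at which $h_\sigma$ takes the same value.
\end{itemize}
A speed is \emph{special} if it is the slope of a coincidence.
\end{definition}

\begin{assumption}\label{as:generic}
The zeros of $g$ are simple and those of $f''$ are isolated. Distinct coincidences have distinct slopes. For each special $\sigma$, the curve $(h_\sigma,g)$ has at most countably many multiple points.
\end{assumption}

A compact interval contains only finitely many coincidences. Indeed the critical points of $h_\sigma$ lie on finitely many branches, and along two branches or zeros $v$, $v'$ the $\sigma$-derivative of $h_\sigma(v)-h_\sigma(v')$ is $v'-v$. Thus Assumption~\ref{as:generic} is a general position requirement. It implies that $f''\neq0$ at the zeros of $g$.

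\subsection{Data and results}

A \emph{relaxation wave} is a nonconstant periodic traveling wave, with finitely many jumps per period, along which $f'-\sigma$ is almost everywhere positive or almost everywhere negative. It \emph{crosses} a value if it takes values on both sides of it.

\begin{assumption}\label{as:data}
The datum $u_0$ is measurable, with values in a compact interval $K$ such that $g(\min K)\geq0\geq g(\max K)$, and it equals zeros $u_\pm$ of $g$ near $\pm\infty$. For some compact interval $I$ containing $K$ in its interior, no relaxation wave with values in $I$ crosses $u_-$ or $u_+$.
\end{assumption}

\begin{proposition}\label{p:data}
Under Assumption~\ref{as:generic}, the condition on relaxation waves holds if $f''$ does not vanish. It also holds if each of $u_-$, $u_+$ is either an endpoint of $K$, or a stable zero that is the smallest or the largest zero of $g$ in $K$.
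\end{proposition}

\begin{proof}
Changing $x$ into $-x$, we only consider relaxation waves $P$ with $h_\sigma'(P)>0$. By \eqref{oleinik}, their downward jumps land on local maxima of $h_\sigma$ and their upward jumps on local minima. If $f''$ does not vanish there is no such jump, so that $P$ is monotone, which is absurd. If the smallest zero $z$ in $K$ is stable, take $I$ such that $g>0$ below $z$. Comparison with spatially homogeneous solutions gives $P\geq z$.

Let $z=\min K$ be unstable and assume that, as $I$ shrinks to $K$, there are waves $P_n$ of speeds $\sigma_n$ that cross $z$. They cannot do so continuously, so they enter $\{P_n<z\}$ through a jump that lands on a local maximum in $[\inf P_n,z]$. Hence $\sigma_n\to f'(z)$ and $f''(z)<0$. Below $z$, $P_n$ decreases between its jumps. So it also jumps from a value in $[\inf P_n,z)$ to a local minimum, which stays away from $z$. In the limit we find a coincidence (C2) of slope $f'(z)$, in addition to the coincidence (C1). This is excluded. The upper end of $K$ is symmetric.
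\end{proof}

\begin{theorem}\label{th:main}
Under Assumptions~\ref{as:generic} and~\ref{as:data}, let $u$ be the entropy solution to \eqref{eq} starting from $u_0$. There exist $p\geq0$, zeros $z_0=u_-,z_1,\dots,z_p=u_+$ of $g$, nonconstant traveling-wave profiles $U_k$ from $z_{k-1}$ to $z_k$ with speeds $\sigma_1\leq\dots\leq\sigma_p$, and functions $\xi_k$ with $\xi_k(t)/t\to\sigma_k$ and $\xi_{k+1}(t)-\xi_k(t)\to+\infty$, such that
\begin{equation}\label{resolution}
\lim_{t\to\infty}\Big\|u(t,\cdot)-z_0-\sum_{k=1}^p\big(U_k(\cdot-\xi_k(t))-z_{k-1}\big)\Big\|_{L^1(\R)}=0\,.
\end{equation}
Moreover:
\begin{enumerate}
\item each $\sigma_k$ is the slope of a coincidence of type {\rm(C2)}, {\rm(C3)} or {\rm(C4)}, or of type {\rm(C1)} with $z$ unstable;
\item unless this coincidence is of type {\rm(C2)} with $z$ stable, $U_k$ is the only wave of speed $\sigma_k$ and one may take $\xi_k(t)=\sigma_kt$;
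\item the states $z_1,\dots,z_{p-1}$ are stable, and a profile with an unstable endstate is equal to it on a half-line.
\end{enumerate}
\end{theorem}

By Lemma~\ref{l:unif}, in the frame of each wave the convergence is also uniform on compact sets that avoid its jumps.

\begin{theorem}\label{th:example}
Let $f(u)=u^3$ and $g(u)=u-u^3$. There exist data supported in $[0,1]$, arbitrarily small in $L^\infty$, for which no decomposition \eqref{resolution} with $\xi_{k+1}-\xi_k\to+\infty$ holds.
\end{theorem}

Until Section~\ref{s:example} both assumptions are in force, and $u$ takes its values in $K$. Shrinking $I$, we arrange that $g$ does not vanish on $I\setminus K$ and that, for special $\sigma$, no endpoint of $I$ lies on a critical level of $h_\sigma$. Zeros, critical points and coincidences always refer to $I$. The letter $M$ denotes a bound on all the speeds involved.

\section{Sign changes and local structure}\label{s:local}

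\subsection{Sturm's principle}

A \emph{subdensity} with velocity $a\in L^\infty$ is a bounded function $\rho\geq0$, continuous in time with values in $L^1_{loc}$, such that $\d_t\rho+\d_x(a\rho)\leq C\rho$ for some constant $C$. By Kru\v zkov's inequality, if $v$ and $w$ are solutions then $(v-w)_+$ is a subdensity with velocity $(f(v)-f(w))/(v-w)$.

Let $\varphi\geq0$ be continuous and Lipschitz in $x$, with $\d_t\varphi$ bounded from above. Mollifying $\varphi$ shows that
\begin{equation}\label{product}
\text{if}\quad\d_t\varphi+a\,\d_x\varphi\leq C\varphi\ \text{ a.e. on }\{\rho>0\}\,,\quad\text{then $\varphi\rho$ is a subdensity.}
\end{equation}
Here $\d_t\varphi$ may be replaced with any bounded function that dominates it. In particular the support of $\rho$ spreads with speeds lying between the bounds of $a$. If $\rho$ vanishes far to the left, its primitive $R=\int_{-\infty}^x\rho$ satisfies $\d_tR\leq CR-a\rho$, so that for any $a'$
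\begin{equation}\label{primitive}
\d_tR+a'\,\d_xR\leq CR+(a'-a)\rho\,.
\end{equation}

We denote by $Z(\phi)$ the number of sign changes of $\phi$ on a given interval, disregarding null sets. It is lower semicontinuous in $L^1_{loc}$.

\begin{lemma}\label{l:sturm}
Let $\rho_1,\dots,\rho_m$ be subdensities with $\rho_i\rho_{i+1}=0$, and let $s<t$. If at time $t$ the product $\prod\rho_i(x_i)$ is positive on a set of positive measure of points $x_1<\dots<x_m$ of an interval $J$, the same holds at time $s$ in $J+[-M(t-s),M(t-s)]$. In particular, for two solutions $v$ and $w$, $Z(v-w)$ is nonincreasing in time. This remains true between two Lipschitz curves near each of which $v-w$ has a fixed strict sign.
\end{lemma}

\begin{proof}
By \eqref{product} we may cut off each $\rho_i$ outside the backward cone. Set $\tilde\rho_1=\rho_1$ and $\tilde\rho_{i+1}=\rho_{i+1}\int_{-\infty}^x\tilde\rho_i$. By \eqref{product} and \eqref{primitive} these are subdensities. Hence $\int\tilde\rho_m$, which is the integral of $\prod\rho_i(x_i)$ over ordered points, cannot vanish at time $s$ unless it vanishes at time $t$. The last claim follows by small time steps.
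\end{proof}

\subsection{Compactness and finiteness}

\begin{lemma}\label{l:unif}
Let $v_n$ be bounded solutions converging in $L^1_{loc}$ on an open set to a function $w\leq k$. Then $\limsup v_n\leq k$ locally uniformly. The same holds with reversed inequalities.
\end{lemma}

\begin{proof}
Otherwise, at some point $P$ the upper limit $\mu$ of the $v_n$ over shrinking neighborhoods exceeds $k$. Work in the frame of speed $f'(\mu)$, with flux $h$. Since $f$ is nowhere affine, we may pick $\lambda\in(k,\mu)$ with $\kappa:=h(\mu)-h(\lambda)\neq0$. Changing $x$ into $-x$, assume $\kappa>0$. Let $\eta$ be small and let $c(t)$ be the homogeneous solution equal to $\mu-\eta$ at $P$. On a small box around $P$ we have $c\geq\mu-2\eta$, and $v_n\leq\mu+\eta$ for large $n$. There the subdensity $\rho=(v_n-c)_+$ has velocity $a=O(\eta)$.

Let $\chi(x)$ be a cut-off equal to $1$ near $P$ and $R=\int_{-\infty}^x\chi\,(v_n-\lambda)_+$. By the entropy inequality, on $\{\rho>0\}\cap\{\chi=1\}$,
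\[
\d_tR+a\,\d_xR\leq-\kappa/2+e_n(t)\,,
\]
where $e_n\geq0$ is a multiple of the measure of $\{v_n(t)>\lambda\}$ in the box, so that $\int e_n\to0$. Fix a time $t_0$ slightly before $P$ such that $m_n:=\max R(t_0,\cdot)\to0$ along a subsequence of any given subsequence; almost every $t_0$ will do. The weight
\[
\varphi=\Big(R+\frac\kappa2(t-t_0)-m_n-\int_{t_0}^te_n\Big)_+
\]
satisfies \eqref{product} and vanishes at time $t_0$. Hence $\varphi\rho=0$ near $P$, where $\varphi>0$ for large $n$. This gives $v_n\leq c$ near $P$, against the definition of $\mu$.
\end{proof}

\begin{lemma}\label{l:osc}
For $\delta,\tau>0$ there is $N$ such that, if $v$ is a solution on $[0,\tau]\times\R$ with values in $K$, then $v(\tau)$ crosses a given band of width $\delta$ at most $N$ times on any unit interval.
\end{lemma}

\begin{proof}
We may assume that $\tau$ is small, and it is enough to treat finitely many bands. Let $c$ be the homogeneous solution that sits at the center of the band at time $\tau$. Let $w_n$ start from a $1/n$-periodic function with mean $c(0)$ that takes, once per period, one value above $K$ and one value below $K$. The rescaled function $w_n(\cdot/n,\cdot/n)$ converges to a periodic solution of the equation without source. Since $f$ is nowhere affine, such a solution converges in $L^1_{loc}$ to its mean as time goes to infinity \cite{Pa}. By $L^1$ stability $w_n\to c$ in $L^1_{loc}$ for positive times, and by Lemma~\ref{l:unif} $w_n(\tau)$ lies inside the band for some $n$. Now $v(0)-w_n(0)$ changes sign $2n$ times per unit length, and we apply Lemma~\ref{l:sturm}.
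\end{proof}

It follows that $v(t)$ has one-sided limits everywhere for $t>0$. It also follows that the translates of $u$ by times $t\geq1$ and arbitrary positions are precompact in $\mathcal C^0_t(L^1_{loc})$. Unless otherwise stated, limits of solutions are taken in this topology.

Furthermore, for each $t>0$ all but countably many points $(t,x)$ are points of continuity of $v$ in space-time. Indeed, shortly before $t$ a unit interval splits into boundedly many intervals on which $v$ oscillates by less than $\delta$, and this bound propagates in cones.

\begin{lemma}\label{l:finite}
Let $v$ be a solution with values in $K$. For every $t>0$ and almost every $c$, $Z(v(t)-c)$ is finite on bounded intervals. If $U$ is strictly monotone on a compact interval, with a Lipschitz inverse, then $Z(v(t)-U(\cdot-y))$ is finite for almost every $(t,y)$.
\end{lemma}

\begin{proof}
Fix $t$. Near a point of continuity where $f''(v)\neq0$, $v(t)$ has bounded variation, by Oleinik's one-sided estimate \cite{Ol}. Let $X$ be a Lipschitz extension of $U^{-1}$. By the coarea formula, for almost all $c$ and $y$ the functions $v(t)-c$ and $x-X(v(t,x))-y$ have locally finitely many sign changes near such points. For almost all $c$ and $y$, their one-sided limits do not vanish at the countably many points of discontinuity. This proves the first claim. It reduces the second one to showing that $\{v=v_*\}$ is negligible when $f''(v_*)=0$.

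Recall that $g(v_*)\neq0$, and let $\phi_t$ be the flow of $g$. On a bounded interval, Lemma~\ref{l:sturm} gives $Z(v(t)-c)\leq N_0(\phi_{t_0-t}(c))$ for $t>t_0>0$, where $N_0$ is integer-valued and almost everywhere finite. For almost every $t$, $N_0$ is approximately continuous at $\phi_{t_0-t}(v_*)$. Then $Z(v(t)-c)$ is bounded along sequences $c\to v_*$ from both sides, and so $\{v(t)=v_*\}$ is a finite union of intervals up to a null set. Finally, if $v(t)=v_*$ on an interval, then $v(s)=\phi_{s-t}(v_*)$ in a triangle above it. Triangles issued from different times are disjoint, so this happens for countably many $t$.
\end{proof}

\subsection{Convergence near a jump}

Let solutions $v_n$ converge to a steady solution $W$ that equals a zero $z$ of $g$ on a half-line. We say that the convergence is \emph{exact} there if, for all $r,S>0$ and all large $n$, $v_n=z$ for $|t|\leq S$ at the points of the half-line at distance at least $r$ from its end.

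\begin{lemma}\label{l:jump}
Let $v_n\to W$ in a frame with flux $h$, where $W$ is steady and jumps at $0$ from $W_-$ to $W_+$. Set $H=h(W_\pm)$.
\begin{enumerate}
\item Let $U_n$ be solutions bounded in $\mathcal C^1$ near the origin, with $U_n(0,0)\to c$, $c$ between $W_-$ and $W_+$ and $h(c)\neq H$. Then for large $n$, $(v_n-U_n)(0)$ changes sign exactly once in a fixed neighborhood of $0$.
\item Let $W=z$ on $(-\infty,0)$, with $h'(z)>0$ and exact convergence. Then for large $n$, in a fixed neighborhood of $0$, $v_n(0)=z$ on the left of some point, while on its right $v_n(0)$ lies on the side of $W_+$ and stays away from $z$ uniformly in $n$.
\end{enumerate}
The mirror image of {\rm(2)} also holds.
\end{lemma}

\begin{proof}
Assume $W_-<W_+$. In case (1), set $c_1=c_2=U_n$. In case (2), set $c_1=z$ and choose a slope in $(0,h'(z))$ such that the line through $(z,H)$ with this slope first meets the graph of $h$ again transversally. This happens at an abscissa in $(z,W_+)$, which we take as the value at time $0$ of a homogeneous solution $c_2$. In both cases, on a small box $[-\tau,0]\times[-r,r]$, we have $h(c_2)\geq H+\kappa$ for some $\kappa>0$, and the graph of $h$ lies above its chord on $[c_1,c_2]$.

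Let $\rho=(v_n-c_1)_+$ and $\rho'=(c_2-v_n)_+$, with velocities $a$ and $a'$. The chord condition gives $a'\leq a$ where $\rho\rho'>0$. Fix $r'\ll\kappa\tau$. For large $n$, by Lemma~\ref{l:unif} or by exactness, $\rho=0$ for $x<-r'$ and $\rho'=0$ for $x>r'$. Define $V$ by $V(-\tau,0)=0$ and
\[
\d_xV=v_n-c_2\,,\qquad\d_tV=h(c_2)-h(v_n)+E\,,\qquad E=\int_0^x(g(v_n)-g(c_2))\,.
\]
If $r$ is small then $|E|\leq\kappa/4$. On $\{\rho'>0\}$ we have $\d_tV+a'\d_xV=E$, and $V(0,0)\geq\kappa\tau-o(1)$. Set
\[
\varphi=\big(V-\kappa(t+\tau)/4-\kappa\tau/4\big)_+\,,\qquad R=\int_{-r}^x\rho\,.
\]
By \eqref{product} and \eqref{primitive}, $R\varphi\rho'$ is a subdensity. It is supported in $|x|\leq r'$, where $\varphi$ vanishes at time $-\tau$ and is positive at time $0$. Hence $R\rho'=0$ at time $0$. This means that $v_n\leq c_1$ on the left of some point and $v_n\geq c_2$ on its right.

In case (2) it remains to check that $v_n\geq z$. By Lemma~\ref{l:unif}, $(z-v_n)_+$ is uniformly small on the box, so its velocity exceeds $h'(z)/2$. It vanishes for $x<-r'$, hence also for $x\leq r'$ at time $0$ if $r'<h'(z)\tau/4$.
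\end{proof}

\section{Plateaus}\label{s:plateaus}

\subsection{Small oscillations are confined}

The datum may oscillate infinitely often about a zero $z$ of $g$. The next lemma confines these oscillations to a strip $\{|x-f'(z)t|\leq R_0\}$, which we call the \emph{zone} of $z$.

\begin{lemma}\label{l:zone}
There are $R_0$, $N$ and $\eta_0>0$ such that the following holds for every zero $z$ and every $t\geq1$, on either side of the zone of $z$.
\begin{enumerate}
\item $Z(u(t)-z)\leq N$. Assume that $z$ is unstable and that $U$ is a traveling wave which, at time $t$ and on $(-\infty,x_1]$, is monotone, is $\eta_0$-close to $z$ and tends to $z$. Then $Z(u(t)-U(t))\leq N$ on $(-\infty,x_1-2]$. The same holds at $+\infty$.
\item Let $z$ be unstable and $0<r\leq1$. Say that $x$ is \emph{mixed} if on $[x-r,x+r]$ the function $u(t)-z$, or its opposite, takes both positive values and values less than $\eta_0r$. There are at most $N$ mixed points at mutual distances at least $4r$.
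\item If $z$ is unstable and $u(t)=z$ on an interval, then $u=z$ at all times in $[1,t]$ on this interval, transported at speed $f'(z)$, and beyond it on the side opposite to the zone.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $z=0$ and work in the frame of speed $f'(0)$, with flux $h$. If $0$ is stable, take at time $1/2$ a datum equal to a small generic constant on an interval outside which $u=u_\pm$, and to $0$ elsewhere. The corresponding solution decays exponentially, so its support stays in a fixed interval. Lemmas~\ref{l:finite} and~\ref{l:sturm} give (1).

Let $0$ be unstable. Since $h''(0)\neq0$, a smooth monotone steady solution passes through $0$. Follow it from $0$ to a small value, jump to the value of opposite sign with the same flux, and follow it back to $0$. This gives a compactly supported steady \emph{cell}, as small as we wish. By Lemma~\ref{l:finite} there are $t_0\in(0,1)$ and a finite juxtaposition $\Sigma$ of cells such that $Z(u(t_0)-\Sigma)<\infty$ and $u(t_0)=u_\pm$ outside the support of $\Sigma$. Choose $R_0$ so that this support lies in $|x|\leq R_0-5$.

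Let $c$ be the homogeneous solution with $c(t)=\eta_0r$. Let $V$ be a solution whose datum $V(t_0)$ lies between $0$ and $c(t_0)$ and vanishes for $|x|<R_0-3$. Then $0\leq V\leq c$, and $c$ decays exponentially backward in time. If $\eta_0$ is small, information therefore travels a distance at most $r$ during $[t_0,t]$. In particular $\Sigma+V$ is a solution on this time interval. On each outer half-line $u(t_0)-V(t_0)$ keeps a constant sign. Hence $Z(u(t)-V(t))$ is bounded outside the zone, uniformly in $t$, $r$ and $V$. The same holds for $-c\leq V\leq0$.

The choice $V=0$ gives the first part of (1). For the second part take $r=1$ and $V(t_0)=U(t_0)$ on $\{x\leq x_1-1,\ |x|\geq R_0-3\}$, with $V(t_0)=0$ elsewhere. For (2), given mixed points $x_1<x_2<\cdots$ of the first kind, take $V(t_0)=c(t_0)$ on the intervals $[x_{2j}-2r,x_{2j}+2r]$ and $0$ elsewhere. Then $u(t)-V(t)$ takes negative values near $x_{2j}$ and positive values near $x_{2j+1}$. The second kind is symmetric.

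For (3), let $u(t)=0$ on $J$ and $t_0\leq s<t$. If $u(s)\not\equiv0$ on $J$, it stays away from $0$ on a subinterval. Add $m$ tiny cells to $\Sigma$ there. The number of intersections with $u$ is unchanged at time $s$, and is at least $2m-1$ at time $t$. This is absurd for large $m$. Hence $u=0$ on $[t_0,t]\times J$. The function equal to $u$ beyond $J$ and to $0$ elsewhere is then a solution that vanishes at time $t_0$, so it vanishes identically.
\end{proof}

Let $\Omega$ be the set of limits of $u(t_n+\cdot,x_n+\cdot)$ with $t_n\to\infty$. Let $\Omega'$ be the subset obtained when the distance from $(t_n,x_n)$ to the zones tends to infinity. Both sets consist of entire solutions, and are closed and translation invariant. Lemmas~\ref{l:unif} and~\ref{l:zone} have the following consequence.

\medskip
\noindent(E) \emph{If a limit equals an unstable zero $z$ on an open set located outside the zone, then the approximating solutions are eventually equal to $z$ near each point of this set, and beyond it on the side opposite to the zone.}
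\medskip

Indeed, by (2) with $r$ small they equal $z$ on a subinterval of any given interval, and (3) applies. It follows that Lemma~\ref{l:zone} and (E) hold for the elements of $\Omega'$, at all times, with zones located at $+\infty$ or $-\infty$. In particular, convergence to a nonconstant wave of $\Omega'$ is exact on any half-line where this wave equals an unstable zero.

\subsection{The core}

Remove from $K$ the open $\eta_0$-neighborhoods of the unstable zeros. For small $\eta_0$, each component of the remaining set is positively invariant under the flow of $g$ and is attracted exponentially by a stable zero. An interval is \emph{calm} for $v(t)$ if on it $v(t)$ takes its values in a single component, or is identically equal to an unstable zero. The \emph{core} at time $t$ is the set of $x$ such that $[x-1,x+1]$ is not calm.

For $v=u$ and $t\geq1$, and for $v\in\Omega$, Lemma~\ref{l:zone}(2) and the comparison principle give the following, with uniform constants.
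\begin{itemize}
\item[(K1)] The core is covered by $N$ intervals of length $1$, for a suitable $N$.
\item[(K2)] If the core at time $t-s$ misses $[x-Ms,x+Ms]$, then $x$ is not in the core at time $t$. Moreover $|v(t)-z|\leq C\eD^{-\gamma s}$ on $[x-1,x+1]$ for some zero $z$, and $v(t)=z$ there if $z$ is unstable.
\end{itemize}
By Lemma~\ref{l:unif} and (E), we also have:
\begin{itemize}
\item[(K3)] A limit centered at core points, whose distance to the zones tends to infinity, is not equal to a zero of $g$ on $[-1,1]\times[-2,2]$.
\end{itemize}

Call \emph{trivial} the constant solutions. By (K2), a nontrivial element of $\Omega$ has a nonempty core at all sufficiently negative times. By (K1), along a sequence of times $t_n$ there are thus at most $N$ nontrivial limits at mutually diverging positions. After extraction we may choose a maximal family of them, which we call a \emph{decomposition}. Between two consecutive positions, and far from both, $v(t_n)$ is uniformly close to a single zero of $g$, which we call a \emph{plateau}. If all the members of a decomposition are traveling waves of the same speed, we call it a \emph{terrace}.

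The only use of the condition on relaxation waves is the following.

\begin{lemma}\label{l:relax}
Let $P$ be a relaxation wave of speed $\sigma$ with values in $I$. For $v=u$ and $t\geq1$, or for $v\in\Omega$, $Z(v(t)-P(\cdot-\sigma t-y))$ is bounded by a periodic function of $y$ that is finite almost everywhere and independent of $t$. Moreover $P$ crosses no plateau.
\end{lemma}

\begin{proof}
For $u$, combine Assumption~\ref{as:data} with Lemmas~\ref{l:finite} and~\ref{l:sturm}. For limits use lower semicontinuity, together with the continuity in measure of translations. If $P$ crossed a plateau, the count for $u$ would be unbounded in time for every $y$.
\end{proof}

\section{Flux through lines and resolution at most times}\label{s:lines}

\subsection{Half-profiles}

Fix $\sigma$ and write $h=h_\sigma$. A \emph{fold} is a local extremum of $h$. A level $H$ is \emph{regular} if it is not the value of $h$ at a critical point, at a zero of $g$, or at an endpoint of $I$.

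To each root $v$ of $h=H$ with $h'(v)>0$ we attach a \emph{left half-profile} $L$ on $(-\infty,0]$, with $L(0)=v$, as follows. As $x$ decreases, solve $h(L)'=g(L)$ in the interval on which $h$ increases. Thus $L$ moves away from stable zeros. It either tends to an unstable zero as $x\to-\infty$, or reaches $\d I$, or reaches a fold. In the last case let $L$ jump, in the direction in which it was moving, to the first point where $h-h(L)$ changes sign. This jump satisfies \eqref{oleinik}, and $h$ is increasing at the landing point. If the landing point is a zero of $g$, $L$ stays there. Otherwise we start again. If $L$ reaches $\d I$, or finds no landing point inside $I$, we set it equal to the corresponding endpoint of $I$ from there on.

\emph{Right half-profiles} $R$ on $[0,\infty)$ are attached in the same way to the roots with $h'(v)<0$, using the intervals on which $h$ decreases.

Since there are finitely many folds, a half-profile consists of a bounded \emph{initial part}, followed by an \emph{asymptotic part} of one of four kinds:
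\begin{itemize}
\item an endpoint of $I$;
\item a constant zero $z$;
\item a small monotone tail converging to an unstable zero $z$;
\item a relaxation wave.
\end{itemize}
In the second and third cases $h'(z)>0$ for $L$ and $h'(z)<0$ for $R$. The initial part stays away from stable zeros, and is made of finitely many monotone arcs with Lipschitz inverses.

For a solution $v$ with values in $K$, set
\[
\cZ(t,y):=\sum_LZ\big(v(t)-L(\cdot-y)\big)+\sum_RZ\big(v(t)-R(\cdot-y)\big)\,,
\]
where the sums run over the half-profiles of level $H$ and each count is taken on its half-line. A point $(t,y)$ is \emph{regular} if, near $y$, $v(t)$ stays in a compact subset of a single component of $I\setminus\{h=H\}$. At such a point let $\chi(t,y)$ be $1$ if $h(v)>H$ and $0$ otherwise.

\begin{lemma}\label{l:flux}
If $(t,y)$ and $(t',y')$ are regular points on a line of speed $\sigma$, with $t<t'$, then
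\[
\cZ(t',y')+|\chi(t',y')-\chi(t,y)|\leq\cZ(t,y)\,.
\]
The same holds for counts taken between two Lipschitz curves, one on each side of the line, near which each of the differences has a fixed strict sign.
\end{lemma}

\begin{proof}
Let $v_1<\dots<v_m$ be the roots. The signs of $h'(v_i)$ alternate. Add the endpoints $v_0$ and $v_{m+1}$ of $I$ as constant half-profiles, with sides chosen so that left and right still alternate. For $0\leq i\leq m$, glue along the line the half-profiles attached to $v_i$ and $v_{i+1}$. The resulting jump satisfies \eqref{oleinik}: it is upward if $h>H$ on $(v_i,v_{i+1})$, and downward otherwise. We thus obtain a traveling wave $U_i$.

Lemma~\ref{l:sturm} applies to $v$ and $U_i$ even if $U_i$ takes values in $\d I$. Indeed Kru\v zkov's inequality is local. Near a jump to an endpoint of $I$, we may modify $f$ outside $I$ and move the constant value outward to make the jump admissible. A bounded error in the source is harmless where $|v-U_i|$ is bounded below.

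At a regular point, $Z(v-U_i)$ is the sum of the counts of the two halves, plus $1$ if $v\in(v_i,v_{i+1})$ there. Each root borders exactly one interval where $h>H$ and one where $h<H$. So the sum of the $Z(v-U_i)$ over upward jumps is $\cZ+\chi$, and the sum over downward jumps is $\cZ+1-\chi$. Both are nonincreasing.
\end{proof}

\begin{proposition}\label{p:lines}
Let $v=u$ or $v\in\Omega'$, and let $\sigma\in\R$. Then $h_\sigma(v(t,\cdot+\sigma t))$ converges in $L^1_{loc}$ as $t\to\infty$, and every limit of $v$ along the line $x=\sigma t$ is a traveling wave of speed $\sigma$.
\end{proposition}

\begin{proof}
For almost every line and almost every $H$, $\cZ$ is finite at some large regular time. For initial parts this is Lemma~\ref{l:finite}, and for relaxation waves it is Lemma~\ref{l:relax}. For constants and tails it is Lemma~\ref{l:zone}(1), since the relevant zone eventually lies on the other side of the line. By Lemma~\ref{l:flux}, along any sequence of times $\chi$ is eventually constant for almost every $(y,H)$. Integration in $(y,H)$ gives the convergence.

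In the moving frame a limit $w$ therefore has a flux $H(x)$ independent of time, and $\d_tw=g(w)-H'$. So $w(\cdot,x)$ is Lipschitz for almost every $x$. Since it takes finitely many values, it is constant.
\end{proof}

\subsection{The waves of $\Omega$}

\begin{lemma}\label{l:profiles}
Let $W\in\Omega$ be a nonconstant traveling wave of speed $\sigma$. It converges exponentially to zeros of $g$ at $\pm\infty$, and it is constant near an unstable endstate. Its speed is as in Theorem~\ref{th:main}(1). Moreover:
\begin{enumerate}
\item For {\rm(C4)}, $W$ is a single jump from $z_-$ to $z_+$, with $h'(z_-)>0>h'(z_+)$ and strict inequality in \eqref{oleinik} between $z_-$ and $z_+$.
\item For {\rm(C2)} with $h'(z)>0$, $W$ equals $z$ up to a jump. Up to translation, it is determined by its right endstate and by the side from which it reaches this endstate.
\item If $W\in\Omega'$, it consists of finitely many strictly monotone arcs and of at most two constant half-lines. Its flux is not constant, except for {\rm(C4)}.
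\end{enumerate}
\end{lemma}

\begin{proof}
The first sentence follows from (K1) and (K2). Call \emph{backward} a nonconstant arc along which $h$ is a decreasing function. As $x$ increases, such an arc moves away from stable zeros.

Let $v$ be a one-sided limit of $W$, at a finite point or at infinity. Small jumps about $v$ exist only if $v$ is a fold, and they go from the increasing side of $h$ to the decreasing side. Between two of them $W$ must return to $v$ along a backward arc. This is impossible if $v$ is a stable zero. It is also impossible if $g(v)\neq0$, since the flux is then strictly monotone and tends to $h(v)$. If $v$ is an unstable zero, each such jump is a sign change of $W-v$. Hence jumps are finite in number, unless $\sigma$ is of type (C1) with $z$ unstable and $W\notin\Omega'$. A constant piece with $h'\neq0$ can be bounded by a jump on one side only. For $W\in\Omega'$, a constant piece at an unstable zero is a half-line, by (E).

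Assume now that $\sigma$ is neither of type (C3) nor of type (C1) with $z$ unstable. By \eqref{oleinik}, a backward arc can only end at a fold, and from there $W$ follows the rule that defines right half-profiles. Since $W$ has a limit at $+\infty$ and no tail at an unstable zero, it must eventually land on a zero $z$ with $h'(z)<0$. So backward arcs occur only for (C2) with $h'(z)<0$.

On the other hand, near $-\infty$, $W$ is either a backward arc or a constant zero. In the latter case it leaves this zero along a backward arc, or by a jump to a backward arc, or by a jump to another zero, or by a jump to a critical point. The last two possibilities mean (C4) and (C2). This proves the claim on $\sigma$, and also (1) and (3).

In case (2) there is no backward arc. So $W$ starts with the constant $z$, and ends either with a tail or with a jump to a constant $z_+$ such that $h'(z_+)<0$. This jump comes from the first root of $h=h(z_+)$ on one side of $z_+$. From its last arc leftward, $W$ follows the rule that defines left half-profiles. This determines it.
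\end{proof}

\subsection{Most times}

A speed $\sigma$ is \emph{active} for $v$ if, for every $\delta>0$, the core meets the sector $|x-\sigma t|\leq\delta t$ at arbitrarily large times.

\begin{proposition}\label{p:most}
Let $v=u$ or $v\in\Omega'$. There are finitely many active speeds, they are special, and the core lies within $o(t)$ of the corresponding rays. There is a set of times of density one along which every limit of $v$, centered in a thin sector about an active speed $\sigma$, is a traveling wave of speed $\sigma$.
\end{proposition}

\begin{proof}
If $\sigma$ is not special, limits along $x=\sigma t$ are trivial, by Proposition~\ref{p:lines} and Lemma~\ref{l:profiles}. By (K3) the distance from this line to the core tends to infinity. By (K2), between two such lines the core is present either at all large times or at none. By (K1) there are thus at most $N$ active speeds, and the core lies within $o(t)$ of their rays.

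Work in the frame of an active speed, with flux $h$, and fix a regular level $H$. Take $\Lambda$ so large that $[-1/\Lambda,1/\Lambda]$ contains no other active or special speed. For large $|y|$, consider the time $t_y=\Lambda|y|$. At that time $v$ is close to a zero of $g$ on a long interval about $y$, and equal to it if it is unstable. So initial parts contribute a bounded amount to $\cZ(t_y,y)$. The relevant zones are on the far side of the line, so constants and tails contribute a bounded amount too. By Lemma~\ref{l:relax}, for each $\eta>0$ there is therefore $C_\eta$ such that $\cZ(t_y,y)\leq C_\eta$ for large $|y|$, except on a set $B$ that has measure at most $\eta$ in each unit interval.

Fix $\tau\in\R$ and let $D(t)$ be the supremum, over the unit intervals of the sector, of the $L^1$ norm of $h(v(t+\tau))-h(v(t))$. By (K1) and (K2), for any $S>|\tau|$,
\[
D(t)\leq C\eD^{-\gamma(S-|\tau|)}+\iint_{y\in E(t)}|\chi(t+\tau,y)-\chi(t,y)|\dD y\dD H\,,
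\]
where $E(t)$ is a union of $N$ intervals of length $C_S$ within $o(t)$ of the origin. We integrate over $t\in[T,2T]$.
\begin{itemize}
\item Bounded values of $y$ contribute $o(T)$, by Proposition~\ref{p:lines}.
\item For fixed $H$, the set $B$ contributes at most $C_S'\,\eta T$.
\item Each remaining $y$ satisfies $t_y\leq T/2$. By Lemma~\ref{l:flux} it contributes at most $C_\eta|\tau|$, and these $y$ fill a set of measure $o(T)$.
\end{itemize}
By dominated convergence in $H$, the mean of $D$ over $[T,2T]$ tends to $0$. So there is a set of density one along which $D\to0$ for all rational $\tau$. The corresponding limits have a flux independent of time, hence are steady.

Finally, if the speed were not special, (K3) would provide a nontrivial steady limit, against Lemma~\ref{l:profiles}.
\end{proof}

\section{Resolution at all times}\label{s:all}

We fix a speed that is active for $u$ and move to its frame, with flux $h$. We consider a sector $|x|\leq\delta_0t$ so thin that no other special speed lies in $[-2\delta_0,2\delta_0]$. By (K2), along its sides $u$ converges exponentially to zeros of $g$, and is eventually equal to the unstable ones. We use lines of small speed $\eps\neq0$ and write $\cZ_\eps$ for the corresponding count. For $u$, it is taken between the sides of the sector unless otherwise stated. By Lemma~\ref{l:relax}, asymptotic parts cross no plateau, so that Lemma~\ref{l:flux} applies.

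\subsection{Computing the counts}

Let $v_n\to W$, where $W\in\Omega'$ is a nonconstant steady wave, and let $U_n$ be translates of half-profiles. We say that $W$ and $(U_n)$ are \emph{separated} at $x$ in each of the following cases.
\begin{enumerate}
\item[(i)] $W$ is continuous at $x$, and $W(x)$ is not a cluster value of $U_n(x_n)$ for $x_n\to x$.
\item[(ii)] $x$ is interior to a half-line on which the convergence is exact.
\item[(iii)] $W$ jumps at $x$, $U_n$ is bounded in $\mathcal C^1$ near $x$, and $U_n(x)\to c$, where $c\notin[W_-,W_+]$ or $h(c)\neq h(W_\pm)$. Here $[W_-,W_+]$ is the closed interval spanned by the jump.
\item[(iv)] $x$ is the end of an exact half-line where $W=z$, with $h'(z)\neq0$. Near $x$, $U_n\to z$ uniformly and $U_n-z$ has a constant sign.
\end{enumerate}
By Lemmas~\ref{l:unif} and~\ref{l:jump}, if they are separated at every point of a compact interval $J$, then for large $n$
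\begin{equation}\label{same}
v_n(0)-U_n\ \text{ and }\ W-U_n\ \text{ have the same sequence of signs on }J\,.
\end{equation}
Outside large compact neighborhoods of the waves of a terrace, the signs also agree provided that each plateau is either exact or uniformly avoided by $U_n$. We use this without further mention.

We now let $\eps\to0$ with a fixed sign. Let $H$ be regular for $\eps=0$ and let $U_\eps$ be one of the half-profiles. The order of the values of $h(v)-\eps v$ at critical points, at zeros of $g$ and at $\d I$ does not depend on small $\eps$, as far as critical values are concerned. So $U_\eps$ passes through a fixed sequence of folds, and its arcs converge. Their lengths converge as well, with one exception: $U_\eps$ may land at a distance of order $|\eps|$ from a stable zero $z$. This requires a coincidence (C2) involving $z$, and then $U_\eps\to z$ from that point on, with a constant sign on compact sets. Apart from this exception, $U_\eps$ stays uniformly away from stable zeros, its initial part has bounded length, and its period, if any, has a positive limit.

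\begin{lemma}\label{l:same}
Let $v_n\to W$ and $U_\eps$ be as above, and let $(y_n)$ be any sequence. Assume that $U_\eps$ has no tail converging to a zero where $h'=0$. If $U_\eps$ lands near a stable zero $z$, assume that the convergence is exact on any half-line where $W=z$. If $\eps_n\to0$ fast enough, then for each compact $J$, \eqref{same} holds with $U_n=U_{\eps_n}(\cdot-y_n-y)$ for all $y\in[0,1]$ outside a set whose measure tends to $0$.
\end{lemma}

\begin{proof}
If $\eps_n\to0$ fast enough, then after extraction $U_{\eps_n}(\cdot-y_n)$ converges to a steady profile $U$. The convergence is in $\mathcal C^1$ outside a discrete set. At the points of this set the cluster values are one-sided limits of $U$ or critical points of $h$. It suffices to check separation for all but countably many $y$.

Two nonconstant steady arcs that meet at an interior point coincide, and for a given pair of arcs this happens for one $y$ at most. Likewise, only countably many $y$ bring an exceptional point of $U$, or an end of an arc of $W$, to a place where the other profile is nonconstant and has the same flux.

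There remain the constant pieces at zeros $z$. If $W=z$ on a half-line and $z$ is a cluster value of $U_n$, then $z$ is unstable or is the stable landing zero. In both cases the convergence is exact and (ii) applies. If $U=z$ on an interval, then $h'(z)\neq0$. So $W$ takes the value $z$ only on an exact half-line, and by \eqref{oleinik} a jump of $W$ that strictly crosses $z$ has a flux different from $h(z)$. Thus one of (i)--(iv) applies.
\end{proof}

Consider a terrace $W_1,\dots,W_p$ in $\Omega'$ with plateaus $z_0,\dots,z_p$, and fix $\eps\neq0$ and $H$. For a half-profile $U$, let $\nu(W_j,U)$ be the number of sign changes of $W_j-U$ when $W_j$ is placed far in the asymptotic part of $U$. This does not depend on the position. For a relaxation wave, the count is monotone in the position by Lemma~\ref{l:sturm}, since the speeds differ, and it is periodic. For a tail at a zero $z$ with $h'(z)\neq0$, the only tails for which we use $\nu$, the wave $W_j$ meets the level $z$ only at its jumps or on a half-line.

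When the line lies in the $k$th plateau, far from the waves, the expected value of $\cZ_\eps$ is
\[
\Phi_k:=\sum_L\Big(Z(z_k-L)+\sum_{j\leq k}\nu(W_j,L)\Big)+\sum_R\Big(Z(z_k-R)+\sum_{j>k}\nu(W_j,R)\Big)\,.
\]
By lower semicontinuity, along a sequence of times giving this terrace, and for a line in the $k$th plateau whose distance to the waves diverges,
\begin{equation}\label{lower}
\liminf\cZ_\eps\geq\Phi_k\,.
\end{equation}

\subsection{Riemann shocks}\label{ss:shock}

Assume that the coincidence is of type (C4). By Lemma~\ref{l:profiles}(1), Proposition~\ref{p:most} and (K3), along some $t_n\to\infty$ the terrace in the sector consists of exactly one shock, located at $\xi_n$. We use barriers in the manner of \cite{FM}.

Given $\eta>0$, let $u^\pm$ be the single shocks obtained as follows. Replace each stable state $z$ with $z\pm\eta\,\eD^{-\gamma'(t-t_n)}$, where $\gamma'$ is small, and leave the unstable states unchanged. Start the jump at distance $\eta$ from $\xi_n$, on the appropriate side, and move it by the Rankine--Hugoniot condition. The jump remains admissible and travels a distance $O(\eta)$, and $u^-$, $u^+$ are a subsolution and a supersolution.

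For large $n$ we have $u^-\leq u\leq u^+$ in the sector at time $t_n$, by Lemma~\ref{l:unif}, (E) and Lemma~\ref{l:jump}(2). These inequalities also hold near the sides of the sector at later times, hence in the whole sector. Since $\eta$ is arbitrary, $u$ converges in the sector to a fixed translate of the shock.

\subsection{Pinned waves}\label{ss:pinned}

Assume that the coincidence is of type (C3), or of type (C1) or (C2) with $z$ unstable. By Proposition~\ref{p:lines}, all limits along $x=0$ are steady and share the same flux $H_0$. For two of them, $(h(W),g(W))=(H_0,H_0')$ almost everywhere, so they may differ only where $(H_0,H_0')$ is a multiple point of $(h,g)$. There are countably many such points, and $H_0'=0$ almost everywhere on each level set of $H_0$. A difference on a set of positive measure would thus give a coincidence (C4). Hence $u(t)$ converges locally to a single steady state $W_0$, possibly constant. It remains to rule out waves that escape sublinearly.

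\begin{lemma}\label{l:pinned}
In the sector, the core is eventually contained in a fixed bounded interval.
\end{lemma}

\begin{proof}
By symmetry we work on $[R_1,\delta_0t]$. Take $R_1$ large, so that near $x=R_1$ the solution is eventually very close to $W_0(+\infty)$, and equal to it if it is unstable. We take counts between $x=R_1$ and $x=\delta_0t$. Here no half-profile lands near a stable zero, so $R_1$ may be chosen independently of $\eps$.

If the claim fails, then by (K2) the core meets this region at all large times, at positions that tend to $+\infty$. By Proposition~\ref{p:most} and (K3), along some $t_n\to\infty$ the region contains a terrace $W_1,\dots,W_p$ in $\Omega'$, with $p\geq1$ and positions $\xi_n^k\to+\infty$, $\xi_n^k=o(t_n)$. The flux of $W_1$ is not constant. So we may choose a regular level $H$ and a point of continuity $x_*$ of $W_1$ such that $h(W_1(x_*))-H$ and $h(z_p)-H$ have opposite signs.

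Take $\eps>0$. A line on the right of the terrace involves the waves only through left half-profiles. Their tails converge to zeros where $h'>\eps$, so Lemma~\ref{l:same} applies to them. Hence there are $n$ and $y$, with $y-\xi_n^p$ large and $y=o(t_n)$, and there is $m$ as large as we wish, such that
\[
\cZ_\eps(t_n,y)=\Phi_p\qquad\text{for}\qquad\eps:=\frac{\xi_m^1+x_*-y}{t_m-t_n}>0\,.
\]
Indeed, for fixed $n$ this $\eps$ is positive for large $m$ and tends to $0$. Its dependence on $y$ is harmless, since the translations excluded in the proof of Lemma~\ref{l:same} depend only on the limiting profiles.

Follow the line of speed $\eps$ through $(t_n,y)$. At time $t_m$ it passes through $\xi_m^1+x_*$, so $\chi$ has changed. By Lemma~\ref{l:flux}, $\cZ_\eps\leq\Phi_p-1$ from then on. But since $\xi_l^p=o(t_l)$, at times $t_l\to\infty$ the line is again far on the right of the terrace. This contradicts \eqref{lower}.
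\end{proof}

\subsection{Drifting waves}\label{ss:drift}

We are left with a coincidence (C2) involving a stable zero, which we denote by $a$. By symmetry we assume $h'(a)>0$. All limits in the sector belong to $\Omega'$, and by Lemma~\ref{l:profiles}(2) all the waves of a steady terrace start from $a$.

\begin{lemma}\label{l:unique}
The steady terrace $W_1,\dots,W_p$ obtained in the sector does not depend on the sequence of times.
\end{lemma}

\begin{proof}
The unstable zeros cut $K$ into basins. Call \emph{itinerary} of $u(t)$ the sequence of basins that it visits across the sector, with jumps filled in. It is finite by Lemma~\ref{l:zone}(1). Apply Lemma~\ref{l:sturm} to functions $(u-b)_+$ and $(b'-u)_+$, with $b'\leq b$ unstable zeros, chosen to record the successive extrema of the itinerary. We find that a later itinerary is a subsequence of an earlier one. So the itinerary is eventually constant. By Lemma~\ref{l:jump}, it is then the itinerary of any steady terrace.

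After its last entry into the basin of a stable right endstate, a wave cannot cross this endstate, since a local extremum beyond it would decay by comparison with homogeneous solutions. For the same reason, a nonconstant wave from $a$ to $a$ must leave the basin of $a$. Hence the itinerary tells from which side $W_p$ reaches its right endstate, whether this endstate is stable or not. By Lemma~\ref{l:profiles}(2) this determines $W_p$. We remove its itinerary and iterate.
\end{proof}

A time $t$ is a \emph{$\delta$-visit} if there are $\xi_1(t)<\dots<\xi_p(t)$, at mutual distances at least $1/\delta$, with the following property. For $|s|\leq1/\delta$, $u(t+s)$ differs from $a+\sum_k(W_k(\cdot-\xi_k(t))-a)$ by at most $\delta$ in $L^1$ on every unit interval of the sector. By Proposition~\ref{p:most}, $\delta$-visits have density one for every $\delta$.

\begin{lemma}\label{l:far}
There is $C$ such that the following holds for small $\eps\neq0$ and any compact set $\cH$ of regular levels.
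\begin{enumerate}
\item $\Phi_k\leq C|\log|\eps||$ and $\eps\,(\Phi_{k-1}-\Phi_k)\geq0$. For each $k$, the latter inequality is strict for an open interval of levels.
\item There are $A$ and $\delta$ such that, at all late $\delta$-visits and for $H\in\cH$, we have $\cZ_\eps(t,y)=\Phi_k$ on each unit interval of the $k$th plateau that lies in $|y|\leq\delta_0t/2$ and at distance at least $A$ from the waves, except on a set of measure at most $C|\eps|\log^2|\eps|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:flux} to the solution $W_k$ and to a line that passes through it. The difference between the counts when the line is far on the left and far on the right is $\Phi_{k-1}-\Phi_k$. It is nonzero when $H$ is interior to the range of $h(W_k)-\eps W_k$. This gives the second part of (1).

Let $P$ be one of the finitely many relaxation waves that occur as asymptotic parts. It stays at distance at least $c|\eps|$ from the stable zeros. Its jumps are at mutual distances at least $c$, because the critical values of $h$ are distinct. The arcs of $W_k$ stay away from the unstable zeros. The inverses of an arc of $W_k$ and of an arc of $P$ have derivatives $h'/g$ and $(h'-\eps)/g$. So the translations for which these two arcs meet fill an interval of length at most
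\[
|\eps|\int\frac{\dD v}{|g(v)|}\leq C|\eps|\,|\log|\eps||\,,
\]
where the integral is over their common range. Since $W_k$ converges exponentially, only the $O(|\log|\eps||)$ arcs of $P$ closest to the wave can meet it.

Hence $W_k$ and $P(\cdot-y)$ are separated, except for a set of $y$ that has measure $O(|\eps|\log^2|\eps|)$ in each unit interval. When they are separated, sign changes occur only at jumps, so $\nu(W_k,P)=O(|\log|\eps||)$. Initial parts have boundedly many jumps, and distant tails are always separated from $W_k$. This gives the bound on $\Phi_k$. Claim (2) follows from \eqref{same}, arguing by contradiction along a sequence with $\delta\to0$ and $A\to\infty$.
\end{proof}

\begin{lemma}\label{l:often}
For small $\eps>0$ there are $C_\eps$ and $\delta_\eps$ such that any two late $\delta_\eps$-visits $t<t'\leq2t$ satisfy
\begin{equation}\label{slow}
|\xi_k(t')-\xi_k(t)|\leq\eps\,(t'-t)+C_\eps\,.
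\end{equation}
For every $\delta>0$ there is $S$ such that every late time interval of length $S$ contains a $\delta$-visit.
\end{lemma}

\begin{proof}
If the upper bound on $\xi_k(t')-\xi_k(t)$ failed for large $C_\eps$, a unit interval of lines of speed $\eps$ would go from a plateau of index at least $k$ at time $t$ to a plateau of index less than $k$ at time $t'$, far from the waves at both times. By Lemma~\ref{l:far}, $\cZ_\eps$ would increase along some of them, for a suitable level. This is impossible. The lower bound is obtained with $-\eps$.

We turn to the second claim. Take $\eps>0$ small, and take $\cH$ containing all relevant levels except for a set of measure $\eps$. It suffices to treat $\delta\leq\delta_\eps$. A \emph{run} is a time interval $[s,s+\ell]$ such that some core point of the sector at time $s+\ell$ is at distance at least $\delta_0\ell$ from the core at time $s$.

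\emph{Step 1. Given $\ell_1$, there is $\ell_2$ such that, for late $s$, if $[s,s+\ell_2]$ contains no $\delta$-visit then $[s,s+\ell]$ is a run for some $\ell\in[\ell_1,\ell_2]$.}

Otherwise, take a decomposition $w^1,\dots,w^r$ in the sector along a sequence of counterexamples $s_n$ with $\ell_2\to\infty$. The core of each $w^i$ at time $\ell\geq\ell_1$ lies within $\delta_0\ell+C$ of the origin. Since active speeds are special, the only possible one for $w^i$ is $0$. By Proposition~\ref{p:most}, there are times $\tau_j\to\infty$ along which all limits of all the $w^i$ are steady. By a diagonal argument, $u$ decomposes along some times $s_{n_j}+\tau_j$, with $\tau_j\leq\ell_2$, into a steady terrace. By Lemma~\ref{l:unique} these times are eventually $\delta$-visits, a contradiction.

\emph{Step 2. A run produces changes of $\chi$.}

There is $c_0>0$ such that, for every late core point $(t,x)$ of the sector and every constant $\lambda$,
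\begin{equation}\label{visible}
\int_{t-1}^{t+1}\int_{x-2}^{x+2}|h(u)-\lambda|\geq c_0\,.
\end{equation}
Otherwise a limit would have a constant flux on the box. It would then be steady there with values in the zeros of $g$, hence equal to a single zero as there is no coincidence (C4). This contradicts (K3).

Given a run $[s,s+\ell]$, use (K2) to trace the distant core point back to time $s$ by unit steps of size at most $M$. This provides $c\ell$ core points whose boxes are covered by disjoint intervals $Y$ of lines of speed $\eps$, each of length $6$. By (K1) and (K2), for all but boundedly many of these $Y$, $u(s)$ is on $Y$ as close to a constant as we wish. For those, and for small $\eps$, \eqref{visible} shows that $\chi$ changes during the run for a set of pairs (line, level) of measure at least $c_0/4$. Here $c$ and $c_0$ do not depend on $\eps$.

\emph{Step 3. Conclusion.}

Let $t<t'$ be late $\delta$-visits with no $\delta$-visit in $(t+1,t'-1)$, and set $S=t'-t$. By density, $t'\leq2t$. Call a pair (line, level) \emph{good} if $H\in\cH$ and the equality of Lemma~\ref{l:far}(2) holds at both times. Outside a set of lines of measure $C_\eps$, the other pairs have density $O(\eps\log^2\eps)$. So, if $\eps$ is small and $\ell_1$ is large depending on $\eps$, each run of length $\ell\geq\ell_1$ inside $[t,t']$ changes $\chi$ for a set of good pairs of measure at least $c'\ell$, with $c'$ independent of $\eps$. By Step 1, consecutive runs cover $[t,t']$ up to a length $\ell_2+2$.

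On the other hand, by Lemma~\ref{l:flux}, along a good pair $\chi$ changes at most $C|\log\eps|$ times. It does not change at all if the line is in the same plateau at times $t$ and $t'$. By \eqref{slow}, the lines that change plateau have measure at most $p\,(2\eps S+C_\eps)$. Therefore
\[
c'\,(S-\ell_2-2)\leq C\,|\log\eps|\,(\eps S+C_\eps)\,.
\]
For small $\eps$ this bounds $S$.
\end{proof}

\begin{proposition}\label{p:drift}
There are functions $\xi_k$, defined for all large times, such that $u(t+\cdot,\xi_k(t)+\cdot)\to W_k$ and $\xi_{k+1}(t)-\xi_k(t)\to+\infty$. In the sector, the core lies within a bounded distance of the points $\xi_k(t)$.
\end{proposition}

\begin{proof}
We argue by induction on $k$. Assume that $\xi_1,\dots,\xi_{k-1}$ have been constructed, and that the rest of the core in the sector lies at a diverging distance on their right. Let $x(t)$ be the left edge of this rest, and let $w$ be any limit centered at points $(t_n,x(t_n))$. It is enough to prove that $w$ is a translate of $W:=W_k$.

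By Lemma~\ref{l:often} there are times $s_j\to-\infty$ and $s_j'\to+\infty$ along which $w$ decomposes into $W_k,\dots,W_q$. The index $q$ is the same for both sequences, by \eqref{slow}. Let $\eta_j$ and $\eta_j'$ be the corresponding positions of the first wave.

\emph{Step 1. The left plateau is exact.}

Take $\eps<h'(a)/4$ in \eqref{slow}. Since $\delta_\eps$-visits occur at bounded intervals, (K2) shows that $w$ is close to $a$ on the left of a Lipschitz curve with slope at most $h'(a)/3$, which stays within a bounded distance of the left edge of its core. In that region $|w-a|$ has velocity larger than $h'(a)/2$, so nothing enters through the curve. There $w-a$ decays exponentially, by comparison with homogeneous solutions. As $w$ is entire, $w=a$ in that region.

Around the times $s_j$ and $s_j'$, during longer and longer time intervals, $w$ is uniformly close to $a$ up to any given distance $r>0$ from the first jump of $W$. The same bound on the velocity shows that $w=a$ there. So both convergences to $W$ are exact on the left.

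\emph{Step 2. The first wave has not moved.}

Fix a level $H$ that is regular for $\eps=0$ and interior to the range of $h(W)$. Let $\zeta_\eps(y)$ be the count $\cZ_\eps$ for the solution $W$ and the line at $y$. By Lemma~\ref{l:flux}, $\zeta_\eps$ is nonincreasing if $\eps>0$ and nondecreasing if $\eps<0$, outside a null set. It has a step at some $y_\eps$, which stays bounded as $\eps\to0$.

We take counts for $w$ on the whole line. Lemma~\ref{l:same} applies to the first wave, by Step 1. If $y$ is bounded above, the other waves meet only the asymptotic parts of right half-profiles. These never land near $a$, because $h'(a)>0$, so Lemma~\ref{l:same} applies to them too. Thus, if $\eps_j\to0$ fast enough,
\begin{equation}\label{near}
\cZ_{\eps_j}(s_j,\eta_j+y)=\zeta_{\eps_j}(y)+c_j\,,\qquad\cZ_{\eps_j}(s_j',\eta_j'+y)=\zeta_{\eps_j}(y)+c_j\,,
\end{equation}
with the same constant $c_j=\sum_R\sum_{k<i\leq q}\nu(W_i,R)$. This holds up to a set of vanishing measure, on any sequence of unit intervals that is bounded above.

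Set $d_j=\eta_j'-\eta_j-\eps_j(s_j'-s_j)$. We may assume that $\eps_j(s_j'-s_j)\to0$. By Lemma~\ref{l:flux}, with the same exceptions,
\[
\zeta_{\eps_j}(y-d_j)\leq\zeta_{\eps_j}(y)\,.
\]
If $\eps_j>0$ and $d_j\geq d>0$, this fails for $y\in(y_{\eps_j},y_{\eps_j}+d)$. If $\eps_j<0$ and $d_j\leq-d$, it fails for $y-d_j\in(y_{\eps_j},y_{\eps_j}+d)$. Hence $\eta_j'-\eta_j\to0$. The argument applies to arbitrary subsequences of $(s_j)$ and $(s_j')$, so $\eta_j$ and $\eta_j'$ converge to a common limit $\eta$.

\emph{Step 3. The solution $w$ is steady.}

Now $w(s_j+\cdot,\eta+\cdot)$ and $w(s_j'+\cdot,\eta+\eps_j(s_j'-s_j)+\cdot)$ both converge to $W$. Let $H$ be any regular level. The argument giving \eqref{near} shows that $\cZ_{\eps_j}$ takes the same value at times $s_j$ and $s_j'$ along all lines in a bounded set, except for a set of vanishing measure. By Lemma~\ref{l:flux}, $\chi$ does not change along these lines. Letting $j\to\infty$ and integrating in $H$, we find that $h(w)$ does not depend on time. So $w$ is steady, and $w=W(\cdot-\eta)$.
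\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

By Proposition~\ref{p:most} there are finitely many active speeds, and outside their sectors the core is eventually empty. By Lemma~\ref{l:profiles} and (K3), each active speed falls under one of Sections~\ref{ss:shock}, \ref{ss:pinned} and~\ref{ss:drift}.

We thus obtain finitely many positions at mutually diverging distances, along each of which $u$ converges to a traveling wave. The core stays within a bounded distance of these positions, and they move by at most $C(1+|t-s|)$ between times $s$ and $t$. By (K2), at distance $r$ from them $u(t)$ is within $C\eD^{-c\min(r,t)}$ of the corresponding plateau. Moreover $u(t)=u_\pm$ for $|x|\geq Mt+C$, and the profiles converge exponentially. Together with local convergence, this gives \eqref{resolution}, once the constant limits $W_0$ are discarded.

Claims (1) and (2) and the second part of (3) follow from Lemma~\ref{l:profiles} and Sections~\ref{ss:shock}--\ref{ss:drift}. An unstable intermediate plateau would contain an interval outside the zone. By (E), $u$ would then be constant on one whole side of it, which is impossible as there are waves on both sides.\hfill\qed

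\section{A degenerate example}\label{s:example}

We prove Theorem~\ref{th:example}. Let $f(u)=u^3$ and $g(u)=u-u^3$. The unstable zero $0$ is an inflection point of $f$, so Assumption~\ref{as:generic} fails. The function
\[
U(x)=\big(1-\eD^{-2x_+/3}\big)^{1/2}
\]
is a steady solution, and so is $-U$. If $c$ is a homogeneous solution with $c(0)=\eps\in(0,1)$, then $V=\min(U,c)$ is a solution, and it converges to $U$.

Let $v$ be a solution with $|v|\leq1$ that initially coincides with $V$ on $(-\infty,r)$, for some $r>0$. The velocity of $|v-V|$ is $v^2+vV+V^2\geq\frac34V^2$. It is nonnegative, and it is bounded below by some $\theta>0$ on $x\geq r/2$. Hence $v=V$ for $x<r+\theta t$, and $v(t)\to U$ locally.

Now let $x_j=4^{-j}$ and
\[
u_0=\sum_{j\geq1}(-1)^j\min\big(U(\cdot-x_j),\eps_j\big)\,\One_{(x_j,2x_j)}\,.
\]
We choose the $\eps_j$ recursively, all as small as we wish. By the foregoing, the solution arising from the first $j$ terms is, at some time $T_j\geq j$, within $1/j$ of $(-1)^jU(\cdot-x_j)$ in $L^1(-j,j)$. By $L^1$ stability, we may take all later amplitudes so small that they change the solution at time $T_j$ by at most $1/j$ in $L^1$. Then $u(T_j)-(-1)^jU\to0$ in $L^1_{loc}$, while $u=0$ for $x<0$ at all times.

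Assume that \eqref{resolution} holds. Then $p\geq1$, and $\xi_1(T_j)$ is bounded. Indeed it cannot tend to $-\infty$ along a subsequence, because $u=0$ for $x<0$ and $U_1$ is not constant. It cannot tend to $+\infty$ either, because $U\neq0$. So $U_1$ is a translate of both $U$ and $-U$, which is absurd.\hfill\qed

\end{document}
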